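# Weak approximation for cubic hypersurfaces with a rational point

Claude

*Autonomous unpublished manuscript*

**Abstract.** By means of a new construction of zero-cycles, we establish weak approximation, over any number field, for non-singular cubic forms in seven or more variables that have a rational zero and connected real loci. For diagonal forms with a rational zero five variables suffice, and this is best possible.

## 1. Introduction

Let $C$ be a non-singular cubic form in $s$ variables over a number field $k$, and let $X\subset\mathbb P^{s-1}$ be the hypersurface $C=0$. A conjecture of Colliot-Thélène (see [9, Conjecture 14.1.2]) predicts that $X(k)$ is dense in $\prod_vX(k_v)$ as soon as $s\ge5$. This comprises the Hasse principle, and the assertion that once there is one rational point, there are rational points satisfying any finite collection of soluble local conditions.

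The circle method gives the Hasse principle over $\mathbb Q$ in ten variables (Heath-Brown [13]) and in nine (Hooley [15]). The ten variable theorem has been extended to number fields by Browning and Vishe [4], and to singular forms by Bonolis, Browning, Glas and Wang [3]. Skinner [19] obtained weak approximation over number fields for $s\ge17$, and Swarbrick Jones [20] treated singular hypersurfaces of large dimension. Below nine variables, the unconditional results of this type known to us require special structure, such as a diagonal form in at least seven variables [2], a rational line [12], or three conjugate singular points [8]. Our object is to prove the second assertion of the conjecture without such structure.

**Theorem 1.** *Suppose that $s\ge7$ and $X(k)\ne\emptyset$. Then $X(k)$ is dense in $\prod_vX(k_v)$, where the product omits only those real places at which $X(k_v)$ is disconnected. In particular, weak approximation holds when $k$ is totally imaginary, or when all the real loci of $X$ are connected.*

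For diagonal forms we obtain a complete result.

**Theorem 2.** *Let $s\ge5$ and $a_1,\dots,a_s\in k^\times$. If the hypersurface $a_1x_1^3+\dots+a_sx_s^3=0$ has a $k$-point, then it satisfies weak approximation.*

The number five cannot be reduced, since weak approximation fails for $x_1^3+x_2^3+x_3^3=2x_4^3$ (see [14]). The cases $s=5$ and $s=6$ lie beyond the square-root barrier of the circle method, for the expected number $P^{s-3}$ of solutions of height $P$ then no longer exceeds $P^{s/2}$. In these cases Swinnerton-Dyer [21] derived the Hasse principle over $\mathbb Q$ from the finiteness of Tate–Shafarevich groups. Those groups play no part in our argument.

Both theorems come from a result valid in the whole conjectured range. When $K$ is a field containing $k$, we call $y\in X(K)$ *tangential* if some $K$-line $\ell\not\subset X$ satisfies $\ell\cdot X=2x+y$ with $x\in X(K)$. We call $y$ *inflexional* if one may take $x=y$.

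**Theorem 3.** *Suppose that $s\ge5$ and $X(k)\neq\emptyset$. Let $S$ be a finite set of places, and for $v\in S$ let $y_v\in X(k_v)$ be tangential. Then there are points of $X(k)$ arbitrarily close to $y_v$ for all $v\in S$.*

To see what is at stake, take a prime $p\equiv1\pmod 3$ and a cubic non-residue $a$, and consider
$$x_1^3+x_2^3+x_3^3+p(x_4^3-ax_5^3)=0.$$
Every $p$-adic point reduces to a point of the Fermat curve $E$, and the classes in $E(\mathbb F_p)/3E(\mathbb F_p)$ of three collinear points have sum zero. Chords and tangents therefore never leave the subgroup generated by the initial points. Yet every class contains tangential points, and so Theorem 3 produces rational points in all of them.

What Theorem 3 leaves undecided is 2-primary: on a smooth plane section, the closure of $X(k)$ cuts out a subgroup with quotient killed by 2. We do not dispose of this last ambiguity at disconnected real loci, nor at the finite places for general forms in five or six variables. Nor do we prove anything about the Hasse principle.

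Brüdern and Wooley [5] established the Hasse principle for the system
$$a_1x_1^3+\dots+a_sx_s^3=b_1x_1^3+\dots+b_sx_s^3=0\tag{1.1}$$
over $\mathbb Q$ when $s\ge13$. They suggested that weak approximation might hold whenever each form in the pencil contains at least five variables. They remarked that their method would extend to give this when each form contains at least $s-5$, and identified weak approximation for a single diagonal form as the obstacle in the other cases. We treat those cases, granted one non-singular solution.

**Theorem 4.** *Let $(a_j,b_j)\in\mathbb Z^2\setminus\{(0,0)\}$. Suppose that some rational linear combination of the forms in (1.1) contains exactly $q$ variables, where $5\le q\le s-6$. If (1.1) has a non-singular rational solution, then its non-singular locus satisfies weak approximation.*

In section 2 we state the two results on which Theorem 3 rests. One constructs zero-cycles with prescribed local behaviour, and the other converts them into rational points. After some preparation in section 3, we carry out the conversion in section 4. The construction occupies sections 5 and 6, and the main new idea is in the first of these. Theorem 3 is proved in section 7, and Theorems 1, 2 and 4 in section 8.

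Henceforth $s\ge5$ and $X(k)\neq\emptyset$. We write $C(x,y,z)$ for the symmetric trilinear form with $C(x,x,x)=C(x)$. The third point of $X$ on a chord $xy\not\subset X$ is denoted by $x\circ y$. The word *general* refers to a dense Zariski open set. We use freely that a local point of a smooth irreducible variety can be made general by an arbitrarily small movement.

## 2. Approximation by zero-cycles

Let $S$ be a finite non-empty set of places, put $k_S=\prod_{v\in S}k_v$, and let $Z$ be the closure of $X(k)$ in $X(k_S)$.

An *$S$-algebra of degree $d$* is a product $\mathcal A=\prod_{v\in S}\mathcal A_v$ of étale $k_v$-algebras of degree $d$. A point $\zeta\in X(\mathcal A)$ has a component in $X(F)$ for each field factor $F$ of $\mathcal A$, and it determines an effective zero-cycle of degree $d$ at each $v\in S$. We call $\zeta$ *attainable* if it is a limit of points $z\in X(A)$, where $A$ runs over étale $k$-algebras equipped with isomorphisms $A\otimes k_S\simeq\mathcal A$. Thus $Z$ is the set of attainable points of degree one.

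When $s=5$, let $\mathfrak D$ be the Zariski closure, in the Grassmannian of lines of $\mathbb P^4$, of the set of lines lying in a plane that cuts $X$ in three distinct lines. A line $\lambda$ with $\lambda\cdot X=3O$ is *admissible* if some line meeting $\lambda$ lies outside $\mathfrak D$.

**Theorem 5.** *Let $s=5$, and suppose that $\lambda$ is an admissible $k$-line with $\lambda\cdot X=3O$. Suppose that $S$ consists of finite places, and that $x_v\in X(k_v)\setminus\{O\}$ for $v\in S$. Then there are integers $N\in\{2,4,8\}$ and $M\ge0$, and an attainable point whose cycle at each $v\in S$ is $Nx_v+MO$.*

Next let $E=(E_v)_{v\in S}$ be a family of smooth plane sections of $X$, defined over the fields $k_v$, each having $O\in X(k)$ as a flex. We take $O$ as origin. For $\zeta\in E(\mathcal A)$ we write $\operatorname{Tr}\zeta\in E(k_S)$ for the sum of its geometric points.

**Theorem 6.** *If $\zeta\in E(\mathcal A)$ is attainable and has degree $d$, then $(-2)^{d-1}\operatorname{Tr}\zeta\in Z$.*

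Together these theorems show that $2^jx\in Z$ for some $j$. An elementary argument gives $3x\in Z$ when $x$ is inflexional, and it follows that $x\in Z$.

## 3. Chords and tangents

The use of the composition $x\circ y$ in approximation problems goes back to Manin [17] and Swinnerton-Dyer [22]; see also Tian [23]. We need a version that is uniform in the field of definition.

**Lemma 1.** *Each point $a\in X(\bar k_v)$ has an open neighbourhood $\mathcal N(a)\subset X(\bar k_v)$ with the following property. Let $A$ be an étale $k$-algebra, and let $z\in X(A)$ and $\zeta\in X(A\otimes k_S)$. Suppose that for each field factor $F$ of $A\otimes k_S$ there is a point $a\in X(F)$ such that the $F$-components of $z$ and $\zeta$ both lie in $\mathcal N(a)$. Then $\zeta$ is in the closure of $X(A)$.*

*In particular, the closure of $X(A)$ is open, and so is the set of attainable points in any $X(\mathcal A)$.*

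*Proof.* A smooth cubic hypersurface of dimension at least two with a rational point is unirational [16]. Let $\varphi:\mathbb A^m\dashrightarrow X$ be dominant and defined over $k$, and put
$$\Phi(z,r,r')=(z\circ\varphi(r))\circ\varphi(r').$$
Given $a$, choose $r_0\in k_v^m$ so that $\varphi$ is smooth at $r_0$ and the chord through $a$ and $\varphi(r_0)$ meets $X$ in three distinct points. Then $\Phi$ is regular at $(a,r_0,r_0)$ and takes the value $a$ there. It is also submersive in $r'$, because composition with $a\circ\varphi(r_0)$ is an involution that is regular at both $a$ and $\varphi(r_0)$.

By the implicit function theorem, the equation $\Phi(z,r_0,r')=\zeta$ is solved for $r'$ by convergent power series in local coordinates of $(z,\zeta)$, with coefficients in $k_v(a)$. Choose $\mathcal N(a)$ so that this solution is valid on $\mathcal N(a)^2$.

In the situation of the lemma we thus have $\zeta=\Phi(z,r,r')$ for some $r,r'\in(A\otimes k_S)^m$. It remains only to approximate $r$ and $r'$ by elements of $A^m$. ∎

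We are free to shrink $\mathcal N(a)$, and we take it to be Galois stable when $a\in X(k_v)$.

**Lemma 2.** *Let $Z_A$ denote the closure of $X(A)$ in $X(A\otimes k_S)$.*

*(i) Suppose that $x,y\in Z_A$, and that over each field factor a line not contained in $X$ cuts out $x+y+z$. Then $z\in Z_A$.*

*(ii) Let $K/k$ be quadratic, and let $x\in X(k_S)\cap Z_K$. If $k_v$-lines $\ell_v\not\subset X$ satisfy $\ell_v\cdot X=2x_v+y_v$ for $v\in S$, then $y\in Z$.*

*(iii) Let $E$ be as in Theorem 6. If $x\in E(k_S)$, and each $x_v$ is inflexional on $X$ with $2x_v\ne0$, then $3x\in Z$.*

*Proof.* (i) Since $Z_A$ is open, wherever $x$ and $y$ coincide we may separate them slightly in the direction of the line. Now approximate both by points of $X(A)$, and take the third point of the chord.

It follows that whenever a family $E$ of smooth plane sections is given an origin belonging to $Z$, the set
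$$H=Z\cap E(k_S)\tag{3.1}$$
is an open subgroup of $E(k_S)$.

(ii) Write $K=k(\sqrt\delta)$. Let $\gamma_v$ be an analytic arc on $X$, defined over $k_v$, with $\gamma_v(0)=x_v$ and tangent line $\ell_v$. For small non-zero $\varepsilon\in k_v$, the points $\gamma_v(\varepsilon\sqrt\delta)$ form an element of $Z_K$. Approximate this by $z\in X(K)$. The chord through $z$ and its conjugate is rational and close to each $\ell_v$, so its third point is close to $y$.

(iii) Take a rational line through $O$ close to each of the lines $Ox_v$. Its residual intersection with $X$ is a point over a quadratic étale algebra $A$ that splits at $S$, and this point is close to $(x,-x)$. By Lemma 1 we have $(x,-x)\in Z_A$. Apply (i), using the inflexional line at $x$ and the tangent to $E$ at $-x$. This gives $(x,2x)\in Z_A$. On composing a nearby point of $X(A)$ with its conjugate, we find that $-3x\in H$. ∎

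## 4. Descent by degrees

Residual intersections with auxiliary curves are the classical means of lowering the degree of a point (see Coray [10]). Alexeev and Schreieder [1] handle points of degree four on cubic surfaces by doubling them along tangent directions. We also double the points, and use rational curves through $O$. The conditions on such curves are then linear.

Let $e_1,\dots,e_d$ be vectors representing points of $X$, and fix a vector representing $O$. Let $t_1,\dots,t_d$ be distinct, and put $g(t)=\prod_i(t-t_i)$ and
$$y(t)=g(t)\Big(O+\sum_{i=1}^d\frac{a_ie_i}{t-t_i}\Big).\tag{4.1}$$
Write $c_{ij}=C(e_i,e_i,e_j)$. If no $a_i$ is zero, then differentiation at $t_i$ shows that $g^2$ divides $C(y(t))$ if and only if
$$\sum_{j\ne i}\frac{c_{ij}}{t_i-t_j}\,a_j=-C(e_i,e_i,O)\qquad(1\le i\le d).\tag{4.2}$$

**Lemma 3.** *Let $d\ge2$, let the $e_i$ be general points of a smooth plane section with flex $O$, and let the $t_i$ be general. Then the matrix of (4.2) is invertible, no $a_i$ is zero, and $y(t)$ never vanishes.*

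*Proof.* For $d=2$ the determinant is a non-zero multiple of $c_{12}c_{21}$. For $d=3$ it is a non-zero multiple of $c_{12}c_{23}c_{31}-c_{21}c_{32}c_{13}$. This does not vanish identically, for if $e_1,e_3$ are general and $e_2=-2e_1$ in the group law, then $c_{12}=0$ and $c_{21}c_{32}c_{13}\ne0$.

For larger $d$, split the indices into blocks of size two or three. Put $t_i=\tau_i+\varepsilon t_i'$, where the $\tau_i$ are equal within each block and differ between blocks. As $\varepsilon\to0$, the determinant multiplied by $\varepsilon^d$ tends to the product of the determinants of the blocks. This proves the first assertion.

Suppose that $a_d=0$. When $d=2$, the first equation gives $C(e_1,e_1,O)=0$, which is false. When $d\ge3$, the first $d-1$ equations determine $a_1,\dots,a_{d-1}$ independently of $e_d$ and $t_d$. The last equation then places the non-zero vector $O+\sum_{j<d}a_je_j/(t_d-t_j)$ on the tangent line at $e_d$, and this fails for general $e_d$. By symmetry, no $a_i$ is zero.

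Finally, if $y(t_0)=0$, then $g(t_0)\neq0$, and $y(t)/(t-t_0)$ has the shape (4.1) with the term $O$ omitted. Its coefficients $a_i/(t_i-t_0)$ solve the homogeneous system associated with (4.2), contrary to the first assertion. ∎

*The proof of Theorem 6.* We use induction on $d$, the case $d=1$ being trivial. Let $d\geq2$. A small movement of $\zeta$ on $E$ preserves attainability and changes $\operatorname{Tr}\zeta$ by an element of the open group $H$. We may therefore take $\zeta$ general. Choose also a general $\theta\in\mathcal A$.

At each $v\in S$, apply Lemma 3 with the conjugates of $\zeta$ and $\theta$ as the $e_i$ and $t_i$. The solution of (4.2) is unique, so the resulting polynomial $y_v$ is defined over $k_v$. It gives a morphism of degree $d$ from $\mathbb P^1$ to the plane of $E_v$, and its image is not $E_v$, since $E_v$ has genus one. The resulting plane curve of degree $d$ cuts out a cycle $2\zeta+O+\zeta'$, in which $\zeta'$ is effective of degree $d-1$. Consequently
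$$\operatorname{Tr}\zeta'=-2\operatorname{Tr}\zeta.\tag{4.3}$$

Now take $z\in X(A)$ tending to $\zeta$, and generators of $A$ tending to $\theta$. The system (4.2) formed with these data is eventually invertible, and it yields polynomials $y\in k[t]^s$ tending to each $y_v$. The corresponding rational curves cut out cycles $2z+O+z'$ on $X$. Here $z'$ is effective, is defined over $k$, and tends to $\zeta'$.

By repeating points according to multiplicity, regard $z'$ as a point over an étale algebra of degree $d-1$. There are only finitely many $S$-algebras $\mathcal A'$ of this degree, and each $X(\mathcal A')$ is compact. On passing to a subsequence, we see that $\zeta'$ is the cycle of an attainable point. The theorem follows from (4.3) and the inductive hypothesis. ∎

## 5. Three flexes in a row

In this section and the next we adopt the hypotheses of Theorem 5.

Suppose that three collinear points $R_1,R_2,R_3$ of $X$ are permuted cyclically by a Galois group. If they are flexes of a plane section, then on that curve the class $R_1-R_2$ is Galois invariant. It descends to the ground field when a certain norm equation is soluble. The next two lemmata find such a plane and make the descent explicit.

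**Lemma 4.** *Let $K\supset k$ be a field, and let $L/K$ be cyclic of degree three. Suppose that a $K$-line $\ell\notin\mathfrak D$, not contained in $X$, meets $X$ in distinct points $R_1,R_2,R_3\in X(L)$ that are conjugate over $K$. Represent them by conjugate vectors, and put $h_i(x)=C(R_i,R_i,x)$. Then over an extension of $K$ of degree $1$, $2$ or $4$ there is a plane containing $\ell$ in which $X$ has the equation*
$$h_1h_2h_3=c\,\eta^3,\qquad c\ne0,\tag{5.1}$$
*where $\eta=0$ is the equation of $\ell$ in that plane.*

*Proof.* On $\ell$, the linear form $h_i$ vanishes only at $R_i$. Hence $D=C-\kappa h_1h_2h_3$ vanishes on $\ell$ for some $\kappa\in K^\times$.

The differential of $D$ at $R_i$ is a multiple of $h_i$. It vanishes in the direction of $\ell$, and so it is zero. Every first derivative of $D$ thus restricts on $\ell$ to a quadratic form with three zeros, and therefore vanishes on $\ell$. It follows that for $x$ on $\ell$, and $u$ in a fixed complementary plane, one has
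$$D(x+\eta u)=\eta^2m_u(x)+\eta^3D(u).$$
Here $m_u$ is a binary linear form whose two coefficients are quadratic forms in $u$.

Two plane conics have a common point of degree $1$, $2$ or $4$. Taking $u$ to be such a point, we obtain (5.1) with $c=-D(u)/\kappa$. If $c$ were zero, the section would consist of three distinct lines, and $\ell$ would belong to $\mathfrak D$. ∎

**Lemma 5.** *Suppose that a section (5.1) is given over a number field $K$, where $L$ is now a cyclic cubic étale algebra. Suppose that $c=N_{L/K}(\rho)$. Let $\mathcal W$ be a finite set of places of $K$ at which $L$ splits, and at each of them label the points $R_i\in X(K_w)$ in cyclic order. Then $X$ has effective zero-cycles of degree three over $K$ arbitrarily close to $2R_1+R_3$ at every $w\in\mathcal W$.*

*Proof.* On the plane of the section there is a single linear relation
$$\mu_1h_1+\mu_2h_2+\mu_3h_3=\mu\eta.$$
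We may take $\mu\in K$ and the $\mu_i$ conjugate. No $\mu_i$ is zero, because any two of the $h_i$ are independent on $\ell$.

Let $y_1,y_2,y_3$ be the conjugate coordinates on the $K$-plane $\mathbb P(L)$, with indices taken modulo 3, and let $\rho_i$ be the conjugates of $\rho$. The substitution
$$h_i=\rho_iy_{i+1}^2y_{i+2},\qquad\eta=y_1y_2y_3\tag{5.2}$$
satisfies (5.1) identically. It therefore defines a rational map over $K$ to $X$ from the cubic curve
$$\Gamma:\quad\sum_i\mu_i\rho_iy_{i+1}^2y_{i+2}=\mu y_1y_2y_3.$$

The expressions (5.2) vanish together only at the coordinate points $P_1,P_2,P_3$. At $P_3=(0:0:1)$ the curve $\Gamma$ is smooth, and $y_2$ and $y_1$ vanish to orders 1 and 2. So $h_1,h_2,h_3,\eta$ vanish to orders $2,2,5,3$, and $P_3$ maps to $R_3$. By symmetry we have a morphism $\Gamma\to X$ that sends each $P_i$ to $R_i$.

The line $y_2=0$ cuts out $2P_1+P_3$ on $\Gamma$. Approximate it at the places of $\mathcal W$ by a $K$-line, and take the image of the intersection of that line with $\Gamma$. ∎

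We next need a rational family of such triples. One might adjoin the square root of the discriminant of an arbitrary line section. But conjugation would then reverse the cyclic order, and the two conjugate classes would cancel. We avoid this by combining the reversal with negation on a plane cubic.

The general plane through $\lambda$ cuts $X$ in a smooth cubic, by Bertini's theorem, and we take its flex $O$ as origin. Let $T$ be the fourfold parametrising such a plane together with three points of its cubic satisfying $R_1+R_2+R_3=0$. Put
$$\sigma(R_1,R_2,R_3)=(R_2,R_3,R_1),\qquad\iota(R_1,R_2,R_3)=(-R_1,-R_3,-R_2).$$
These generate a group $G\simeq S_3$.

A general $x\in X$ lies on exactly one of the cubics, and we write
$$\delta(x)=(O,-x,x).$$
This point is fixed by $\iota$ and not by $\sigma$. Thus $\delta$ maps $X$ birationally onto a divisor in $T/G$.

**Lemma 6.** *There is an open set $U\subset T/G$, isomorphic over $k$ to an open subset of $\mathbb A^4$, in which $\delta$ embeds a dense open set $X^\circ\subset X$ as a closed hypersurface. This hypersurface is not linear.*

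*Proof.* Let $K\simeq k(\mathbb A^2)$ be the function field of the space of planes through $\lambda$. Let $E$ be the generic section, and $T_K$ the generic fibre of $T$. The isogeny
$$(g_1,g_2,g_3)\mapsto(g_2-g_3,\;g_3-g_1,\;g_1-g_2)$$
of $T_K$ has as kernel the diagonal copy of $E[3]$. It carries the permutation action of $S_3$ to the action of $G$. Since $T_K/S_3$ is the dual plane $\Pi$ of $E$, we obtain
$$T_K/G\simeq\Pi/E[3].$$

Over $\bar K$, put $E$ in Hesse form with $O=(1:-1:0)$. In the dual coordinates $(u_1:u_2:u_3)$, the action of $E[3]$ is generated by the cyclic permutation and $\operatorname{diag}(1,\omega,\omega^2)$, where $\omega$ is a primitive cube root of unity. Negation interchanges $u_1$ and $u_2$.

The pencil spanned by $u_1^3+u_2^3+u_3^3$ and $u_1u_2u_3$ is the only pencil of cubics all of whose members are invariant under $E[3]$. It is therefore defined over $K$. Exactly one of its nine base points is fixed by negation, so that point is $K$-rational. The generic member of the pencil is thus an elliptic curve $\mathcal E$ with function field $K(\Pi)$. The group $E[3]$ acts freely on $\mathcal E$, and hence acts as the group of translations by $\mathcal E[3]$. Since $\mathcal E/\mathcal E[3]\simeq\mathcal E$, the surface $T_K/G$ is $K$-rational.

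The image of $E$ under $\delta$ is a curve of genus one on this surface. A birational map to $\mathbb P^2$ can contract only geometrically rational curves, so it is an isomorphism at the generic point of this curve. Spreading out over $\mathbb A^2$ gives $U\subset\mathbb A^2\times\mathbb A^2$. The hypersurface $X^\circ$ is not linear, because its general fibre over the first factor has genus one. ∎

At the generic point of $T/\langle\sigma\rangle$, the line through the $R_i$ is generic among the lines meeting $\lambda$. Since $\lambda$ is admissible, Lemma 4 applies. It gives a section (5.1) over a field $\mathbb F\supset k(T/\langle\sigma\rangle)$, of degree $N\in\{2,4,8\}$ over $k(U)$. Let $\pi:B\to U$ be the normalisation of $U$ in $\mathbb F$.

We may shrink $U$ about the generic point of $X^\circ$. Doing so, we arrange that $\sigma$ acts freely above $U$. The covering $T\to T/\langle\sigma\rangle$ then defines a class $\chi\in H^1(B,\mathbb Z/3)$. We put
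$$\beta=(\chi,c)\in\operatorname{Br}(\mathbb F).$$

The fibre of $T$ above $x\in X^\circ$ consists of $\delta(x)$, $\sigma\delta(x)$ and $\sigma^2\delta(x)$. Hence $\chi$ vanishes at every point of $\pi^{-1}(X^\circ)$, and so $\beta$ has no residue along this divisor. After shrinking $U$ again, we may suppose that $B$ is smooth and $\beta\in\operatorname{Br}(B)$. The covering $\chi$ splits $\beta$, and therefore
$$\beta\ \text{vanishes at every point of}\ \pi^{-1}(X^\circ).\tag{5.3}$$

Let $B^\circ\subset B$ be a dense open set on which the data of Lemma 4 specialise, with distinct $R_i$ and with $c\ne0$. Lemma 5 applies at every closed point $b\in B^\circ$ for which $\beta(b)=0$.

## 6. Solving the norm equation

To find such points we use Salberger's device [18], in which Dirichlet's theorem is applied to the values of a function of large degree; for curves of higher genus compare [7]. We require three standard results.

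(a) *Harari's formal lemma* [12, Corollaire 2.6.1]. Since $\operatorname{Br}X=\operatorname{Br}k$ for a smooth hypersurface of dimension at least three (see [9]), the lemma reads as follows in our situation. Let $V\subset X$ be dense and open, let $\alpha_j\in\operatorname{Br}(V)$ be finitely many classes, and let $x_v\in V(k_v)$ for $v\in S$. Then there are a finite set $S_1\supset S$, and points $x_v\in V(k_v)$ for $v\in S_1\setminus S$, such that $\sum_{v\in S_1}\operatorname{inv}_v\alpha_j(x_v)=0$ for every $j$.

(b) *Hilbert's irreducibility theorem with approximation* [11]. A Hilbert subset of $k^n$ is dense in $k_S^n$.

(c) *Dirichlet's theorem.* Non-zero elements given at finitely many finite places of a number field can be approximated by a global element that is a uniformiser at one further finite place and a unit at all the others.

Since $X^\circ$ is not linear, projection from a general point $Q\in X^\circ$ maps $X^\circ$ dominantly to $\mathbb P^3$.

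**Lemma 7.** *Let $Q\in X^\circ(k)$ be such a point. For $v\in S$, let $x_v\in X^\circ(k_v)$, and let neighbourhoods of $x_v$ and $Q$ in $U(\bar k_v)$ be given. Then there is an effective zero-cycle on $B^\circ$, at each point of which $\beta$ vanishes, with the following property. For each $v\in S$, the map $\pi$ sends $N$ of its geometric points into the neighbourhood of $x_v$, and the rest into the neighbourhood of $Q$.*

*Proof.* We begin by choosing a line through $Q$. Write the general point of $\mathbb A^4$ as $Q+t(1,\mathbf a)$, with $\mathbf a\in\mathbb A^3$. Then $\mathbb F$ is the function field of a smooth projective curve over $k(\mathbf a)$, on which $t$ has degree $N$. Let $\xi_j$ be the closed points of this curve at which $\beta$ ramifies, and let $\psi_j$ be the residues there.

Since $\beta\in\operatorname{Br}(B)$ and $\pi$ is finite, no $\xi_j$ lies above $t=0$ or above the generic point of $X^\circ$. Let $r_j$ be the value of $1/t$ at $\xi_j$, and put
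$$\alpha_j=\operatorname{cores}\,(\psi_j,\,1-r_jt)\in\operatorname{Br}k(\mathbf a,t),$$
the corestriction being taken along the residue field extension of $\xi_j$.

Over a dense open set $W\subset\mathbb A^3$, the curve spreads out to a smooth projective family. We may suppose that the $\xi_j$ become disjoint finite étale covers of $W$, that the $r_j$ and $\psi_j$ extend over these covers, and that $\beta$ extends to their complement. We may also suppose that all but finitely many points of each fibre map to $B^\circ$.

The $\alpha_j$ are regular on the open subset $U'$ of $U$ where $\mathbf a\in W$, $t\neq0$, and the norms of the $1-r_jt$ do not vanish. This set meets $X^\circ$. Move the $x_v$ slightly so that they lie in $X^\circ\cap U'$, and apply (a) to the restrictions of the $\alpha_j$. These classes are killed by 3, so we may take $S_1$ to consist of finite places.

By (b), there is a point $P=Q+t_0(1,\mathbf a_0)\in U'(k)$, close to $x_v$ for every $v\in S_1$, for which each $\xi_j$ specialises to a single closed point. Let $\mathcal C$ be the smooth projective curve above $\mathbf a_0$, which need not be connected. We keep the notation $\xi_j$, $\psi_j$, $r_j$ for the specialisations, and write $k_j=k(\xi_j)$. By continuity,
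$$\sum_{w\mid S_1}\operatorname{inv}_w(\psi_j,\,1-r_jt_0)=0,\tag{6.1}$$
where $w$ runs over the places of $k_j$ above $S_1$.

Write $D_\tau$ for the fibre of $t:\mathcal C\to\mathbb P^1$ above $\tau$. By (5.3), the class $\beta$ vanishes at the points of $D_0$. By (5.3) and local constancy, it also vanishes at the points of $D_{t_0}\otimes k_v$ for $v\in S_1$, provided that $P$ is close enough to $x_v$.

Next we construct a divisor on $\mathcal C$. Let $Y$ be the finite set of closed points, other than the $\xi_j$, that lie in $D_0$ or do not map to $B^\circ$. Choose $d$ so large that sections of $\mathcal O(dD_0)$ take arbitrarily prescribed values at the $\xi_j$ and on $Y$.

Then choose a finite set $S_2\supset S_1$ of finite places, containing those above 3, such that $\mathcal C$ has a smooth projective model over the ring of $S_2$-integers with the following properties:

- The closures of the $\xi_j$ are étale, and are disjoint from one another and from the closure of $D_0$.
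- The characters $\psi_j$ are unramified on the closures of the $\xi_j$, and $\beta$ extends to the complement of these closures.
- Integral sections of $\mathcal O(dD_0)$ take arbitrarily prescribed $S_2$-integral values at the $\xi_j$.

Put $f_v=1-t_0/t$ for $v\in S_1$, and $f_v=1$ for $v\in S_2\setminus S_1$. As sections of $\mathcal O(dD_0)$, these have the respective divisors
$$D_{t_0}+(d-1)D_0\qquad\text{and}\qquad dD_0.\tag{6.2}$$

By (c), there is an element $\gamma_j\in k_j$ that is close to $f_v(\xi_j)$ at the places above $S_2$, is a uniformiser at one further prime $\mathfrak p_j$, and is a unit at all other finite places. Apply the reciprocity law to $(\psi_j,\gamma_j)$. In view of (6.1), it shows that $\mathfrak p_j$ splits in the extension defined by $\psi_j$.

The integral sections $f$ with $f(\xi_j)=\gamma_j$ for all $j$ form a coset of a lattice, over the $S_2$-integers, in an affine space over $k$. That affine space has $k_v$-points close to $f_v$. By the Chinese Remainder Theorem, we may choose such an $f$ close to $f_v$ for all $v\in S_2$, and with no zero on $Y$. By (6.2), the image in $B^\circ$ of its divisor has the required position at $S$.

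It remains to show that $\beta(b)=0$ at each zero $b$ of $f$. We check this at every place $w$ of $k(b)$. At the archimedean places there is nothing to prove. Above $S_2$ it follows by local constancy, since $\beta$ vanishes along the divisors (6.2).

At any other place, extend $b$ to an integral point of the model. If its reduction avoids the closures of the $\xi_j$, then $\beta(b)$ is unramified at $w$, and so is zero there. Otherwise it reduces to a prime of some $k_j$. This prime divides $f(\xi_j)=\gamma_j$, because $f(b)=0$, and so it is $\mathfrak p_j$. The residue of $\beta(b)$ at $w$ is then a multiple of the specialisation of $\psi_j$ at $\mathfrak p_j$ (see [9, §3.7]), and this is zero.

The Albert–Brauer–Hasse–Noether theorem now gives $\beta(b)=0$. ∎

*The proof of Theorem 5.* Take $\mathcal N(x_v)$ and $\mathcal N(O)$ disjoint. Choose $x_v'\in X^\circ(k_v)\cap\mathcal N(x_v)$. Since $Z$ is open, we may also choose a general $Q\in X^\circ(k)$ lying in $\mathcal N(O)$ for each $v\in S$. Apply Lemma 7 to these points, with sufficiently small neighbourhoods.

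Let $b$ be a point of the resulting cycle, and let $w$ be a place of $k(b)$ above $v\in S$. Then $\pi(b)$ is close to $x$, where $x$ is either $x_v'$ or $Q$. The three points of $T$ belonging to $b$ are therefore close to the three distinct $k_v$-points $\sigma^i\delta(x)$. Galois conjugation over $k(b)_w$ must fix each of them. So $\chi(b)$ splits at $w$, and we may label the triple so that $(R_1,R_2,R_3)$ is close to $(O,-x,x)$.

Since $\beta(b)=0$, Lemma 5 gives an effective cycle of degree three over $k(b)$ that is close to $2O+x$ at every such $w$. Adding these cycles over all $b$, with multiplicities, we obtain a point $z\in X(A)$ for some étale $k$-algebra $A$. At each $v\in S$, exactly $N$ of its geometric points lie in $\mathcal N(x_v)$, and the others lie in $\mathcal N(O)$. By Lemma 1, replacing the former by $x_v$ and the latter by $O$ produces an attainable point. ∎

## 7. The approximation of tangential points

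We must first supply inflexional points and admissible lines. The lines having contact of order at least three with $X$ at $x$ form the quadric
$$\mathcal Q_x:\quad C(x,x,u)=C(x,u,u)=0,$$
where $u$ is taken modulo $x$. It is given by a quadratic form in $s-2$ variables.

**Lemma 8.** *For general $x$, the quadric $\mathcal Q_x$ is smooth, and $x$ is inflexional over any field over which $\mathcal Q_x$ has a point. When $s=5$ and $O$ is general, the general line of $\mathcal Q_O$ is admissible.*

*Proof.* The Gauss map of $X$ is finite, and hence generically unramified. This says that $\mathcal Q_x$ is smooth for general $x$. Its lines do not all lie in $X$. For otherwise $X$ would contain a divisor of degree two, whereas by Lefschetz's theorem every divisor on $X$ has degree divisible by three. The first assertion follows, since a smooth quadric of positive dimension with one rational point has a Zariski dense set of them.

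Now let $s=5$. The lines of $X$ form an irreducible surface, and two general ones are disjoint [6]. The planes containing two of them therefore form a family of dimension at most three. Hence $\dim\mathfrak D\le5$, and $\mathfrak D$ is not the whole Grassmannian. Consequently the points $y\in\mathbb P^4$ such that every line through $y$ belongs to $\mathfrak D$ form a proper closed subset $Y$.

As $O$ varies generally, the lines of $\mathcal Q_O$ sweep out an irreducible set whose closure strictly contains $X$. This set is dense in $\mathbb P^4$. So the general such line is not contained in $Y$, and is therefore admissible. ∎

*The proof of Theorem 3.* Write $\ell_v\cdot X=2x_v+y_v$. Since $Z$ is closed, we may move the pairs $(x_v,\ell_v)$ slightly. Every $X(k_v)$ has tangential points, so we may also suppose that $S$ contains a finite place.

If $s>5$, fix a rational point of $X$. For each $v\in S$ choose a $\mathbb P^4$ through this point that contains $\ell_v$ and is transverse to $X$ at $x_v$. Approximate these spaces by a general rational $\mathbb P^4$ through the point. It cuts out a smooth threefold with a rational point, having tangent lines close to the $\ell_v$. It is therefore enough to treat $s=5$.

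Choose a general $O\in X(k)$. Let $K/k$ be a totally imaginary quadratic extension that is non-split at the finite places of $S$, and at those where the conic $\mathcal Q_O$ has no point. A conic over a local field acquires a point in every quadratic field extension. Hence $\mathcal Q_O(K)\ne\emptyset$, and Lemma 8 provides an admissible $K$-line $\lambda$ through $O$.

Make the $x_v$ general. At each finite place $w$ of $K$ above $S$, the same fact about conics shows that $x_v$ is inflexional over $K_w$. Moreover, the plane through $\lambda$ and $x_v$ cuts out a smooth cubic $E_w$ on which $2x_v\ne0$.

Work over $K$ with this set of finite places, and let $H$ be the group (3.1). Theorems 5 and 6 show that $H$ contains $2^jx$ for some $j$. Lemma 2(iii) shows that it contains $3x$. Hence $x\in H$.

The closure of $X(K)$ is open and closed, and $X(\mathbb C)$ is connected, so the complex places impose no further condition. Thus $x$ lies in the closure of $X(K)$ in $X(K\otimes k_S)$. Lemma 2(ii) now gives $y\in Z$. ∎

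## 8. Le dénouement

The remaining theorems follow from Theorem 3 and the fact that $Z$ is both open and closed.

*The proof of Theorem 1.* When $s\ge7$, the quadric $\mathcal Q_x$ involves at least five variables, and so has a point over every non-archimedean local field. By Lemma 8, tangential points are dense in $X(k_v)$ at each finite place. At an archimedean place where $X(k_v)$ is connected, the existence of a single tangential point suffices, since $Z$ is open and closed. ∎

*The proof of Theorem 2.* When $x,y\in X(k_S)$ span chords not contained in $X$, write $x\equiv y$ to mean that $x\circ y\in Z$. This relation is unaffected by small movements.

Suppose that $E$ is a family of smooth plane sections with $E(k_S)\neq\emptyset$. By Theorem 3 we may choose its origin $e$ in $Z$. Let $e'\in H$ be the third point on the tangent at $e$. Then $x\circ y=e'-x-y$, and the third point on the tangent at $x$ is $e'-2x$. Theorem 3 therefore gives
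$$2E(k_S)\subset H,\qquad\text{and}\qquad x\equiv y\iff x-y\in H.\tag{8.1}$$
Any three points can be moved onto a smooth plane section. Hence $\equiv$ is transitive whenever the three chords concerned are defined.

Suppose first that $\omega\in k$. Let $x\in X(k_S)$ be general, and let $x[I]$ be obtained from $x$ by multiplying the coordinates indexed by $I$ by $\omega$.

Let $I$ and $J$ be disjoint non-empty sets that do not exhaust the indices. Scale the coordinates of $x$ in $I$, in $J$ and in the remaining set by $u_1$, $u_2$ and $u_3$ respectively. This gives a smooth plane section of the shape
$$A_1u_1^3+A_2u_2^3+A_3u_3^3=0.$$
The automorphism $\operatorname{diag}(\omega^2,\omega,1)$ takes $x[I]$ to $x[J]$. It has no fixed point on this curve, and so it is translation by a point of order three. Such a point lies in $2E(k_S)$, and (8.1) gives $x[I]\equiv x[J]$.

With $x'=x[3]$, we deduce that
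$$x'\equiv x[1]\equiv x[2,3]=x'[2]\equiv x'[3].$$
Thus $x=x'\circ x'[3]$ belongs to $Z$, and so $Z=X(k_S)$.

If $\omega\notin k$, put $K=k(\omega)$. By what has been proved, the point $x[1]\in X(K\otimes k_S)$ is approximated by some $z\in X(K)$. The third point on the chord through $z$ and its conjugate is rational and close to $x$. ∎

*The proof of Theorem 4.* Write $\mathbf x=(\mathbf x',\mathbf x'')$, where $\mathbf x'$ consists of the $q$ variables in question. The system takes the shape
$$F_1(\mathbf x')=F_2(\mathbf x')+F_3(\mathbf x'')=0,$$
in which the diagonal forms $F_1$ and $F_3$ have no zero coefficient. Every non-singular solution has $\mathbf x'\ne\mathbf 0$, and so $F_1$ has a non-trivial rational zero. Note that Theorem 2 approximates vectors as well as projective points, since scalars may be approximated too.

If $F_2$ is a multiple of $F_1$, we may take $F_2=0$. Non-singular solutions then also have $\mathbf x''\ne\mathbf 0$, and we apply Theorem 2 to $F_1$ and $F_3$ separately.

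Otherwise the locus $F_1=F_2=F_3=0$ has codimension three. We may therefore move the given local solutions $\mathbf x_v$ so that $F_2(\mathbf x_v')\ne0$. By Theorem 2 there is a rational zero $\mathbf z'$ of $F_1$ close to each $\mathbf x_v'$. The equation
$$F_2(\mathbf z')\,t^3+F_3(\mathbf x'')=0$$
then has local solutions $(t_v,\mathbf x_v'')$ with $t_v$ close to 1.

This equation involves at least seven variables. Every diagonal cubic form over $\mathbb Q$ in seven or more variables has a non-trivial zero, by a theorem of Baker [2]. A second application of Theorem 2 therefore gives a rational solution $(t,\mathbf z'')$ close to each $(t_v,\mathbf x''_v)$. The vector $(t\mathbf z',\mathbf z'')$ solves (1.1) and is close to every $\mathbf x_v$. ∎
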